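\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wM}{\widehat{M}}
\newcommand{\wG}{\widehat{\Gamma}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}

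\begin{document}

\title[Profinite approximation and the Brauer--Manin obstruction]
{Profinite approximation and the Brauer--Manin obstruction over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational points of a curve of genus at least two over a global field are
conjectured to be dense in its Brauer--Manin set. Over global function fields
this is known for non-isotrivial curves. We prove it for isotrivial curves,
which completes the function field case. More generally, we prove the adelic
Mordell--Lang conjecture for all subvarieties of isotrivial abelian varieties,
and Skolem's local--global conjecture for exponential equations over global
function fields. We also show that an open homomorphism between the fundamental
groups of proper hyperbolic curves over a finite field is geometric if it respects
the Galois group and the decomposition groups. All of these follow from one
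approximation theorem: a profinite combination of maps from a curve to an
abelian variety or a torus that lands in a subvariety at a positive proportion of
places is a limit of actual maps into that subvariety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sect:intro}

\subsection{Adelic points on curves}

Let $C$ be a smooth, projective, geometrically connected curve of genus at least
two over a global field $K$. Global reciprocity confines $C(K)$ to the closed
subset $C(\Ad_K)^{\Br}$ of adelic points orthogonal to the Brauer group.
Scharaschkin \cite{Sch} and Skorobogatov \cite{Sko} asked whether this accounts for
every failure of the Hasse principle on curves. The stronger expectation, stated
by Stoll \cite{Sto} for number fields and by Poonen and Voloch \cite{PV} in general,
is that
\begin{equation}
\label{eq:conj}
C(\Ad_K)^{\Br}=\overline{C(K)} .
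\end{equation}
Behind it lies the \emph{adelic Mordell--Lang conjecture}: for a closed
subvariety $Y$ of an abelian variety $A$ over $K$,
\begin{equation}
\label{eq:aml}
Y(\Ad_K)\cap\overline{A(K)}=\overline{Y(K)} .
\end{equation}

Let $K$ be a global function field. Poonen and Voloch \cite{PV} proved
\eqref{eq:aml} for coset-free $Y$ when $A$ has no isotrivial quotient and has
finite $p$-primary torsion over $K^{\mathrm{sep}}$. Creutz \cite{Cr} removed the
hypotheses on cosets and torsion, and Creutz and Voloch \cite{CV3} proved
\eqref{eq:conj} for every non-isotrivial curve.

The isotrivial case is of a different nature. If $C$ is defined over $\F_q$ and
$K=\F_q(D)$, then $C(K)$ is the set of morphisms $D\to C$. It is stable under
Frobenius, and its closure is uncountable as soon as it contains a nonconstant
map. Creutz and Voloch \cite{CV1} reduced \eqref{eq:conj}, for such constant
curves, to a question about homomorphisms between the groups of
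$\overline\F_q$-points of the two Jacobians. They answered it when $D$ has smaller
genus than $C$. In \cite{CV2} they proved the analogue for \'etale descent when the
Jacobian of $C$ is not an isogeny factor of that of $D$. In both situations there
is no nonconstant map $D\to C$. To our knowledge, the general case has remained
open.

\subsection{Profinite approximation}

Our approximation theorem has an analogue in work of Suciu on profinite completions and
cohomology jump loci \cite[Thm.~A and Prop.~6.3]{Su}. There, a
$\widehat\Z$-linear map is known to match the torsion points of certain
subvarieties of complex tori. It is then approximated, modulo any prescribed
integer, by an \emph{integral} homomorphism that matches the subvarieties
themselves. The Galois stability of these subvarieties accounts for the units by
which a profinite map may differ from an algebraic one.

Conjecture \eqref{eq:aml} for a constant abelian variety asks for the same kind of
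approximation. Up to constants, a point $\psi$ of $\overline{A(K)}$ is an element of
$\Hom(J_D,A)\otimes\widehat\Z$. It acts on the points of $J_D$ over $\overline\F_q$,
all of which are torsion. If it carries those of $D$ into $Y$, we must
approximate it by integral maps that carry $D$ into $Y$.

The subvarieties in \cite{Su} are unions of cosets, so the conditions to be
preserved are linear. Ours are not, and we use Galois stability to compensate.
On the points of $D$ over $\F_Q$, the map $\psi$ agrees with a morphism of degree
$O(Q)$. This is too large, by a constant factor, for a count of zeros to force that
morphism into $Y$. But the Frobenius twists $F^i\psi$ also take values in $Y$, and
by the box principle some of their \emph{differences} agree on $D(\F_Q)$ with
morphisms of degree at most $\varepsilon Q$. These differences take values in a
variety that does not depend on $\varepsilon$ or $Q$. For them the count of zeros
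succeeds, and a map to $Y$ can be recovered.

\subsection{Results}

Throughout this subsection, $K$ is a global function field. A variety over $K$ is
\emph{isotrivial} if, over a finite separable extension, it is isomorphic to a variety
defined over a finite field.

\begin{theoremalph}
\label{thm:curves}
For every smooth, projective, geometrically connected curve $C$ of genus at
least two over $K$, we have $C(\Ad_K)^{\Br}=\overline{C(K)}$. In particular, $C$ has
a rational point if and only if $C(\Ad_K)^{\Br}$ is nonempty.
\end{theoremalph}

For non-isotrivial curves this is the theorem of \cite{CV3}. The isotrivial case is
contained in the next result, which makes no assumption on the subvariety.

\begin{theoremalph}
\label{thm:aml}
Let $A$ be an isotrivial abelian variety over $K$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \label{aml-i}
Every closed subvariety $Y\subseteq A$ satisfies
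$Y(\Ad_K)\cap\overline{A(K)}=\overline{Y(K)}$.
\item \label{aml-ii}
Every closed subvariety $Y$ of a torsor under $A$ satisfies
$Y(\Ad_K)^{\Br}=\overline{Y(K)}$.
\end{enumerate}
\end{theoremalph}

The method applies equally to tori. Skolem \cite{Sk} conjectured that an
exponential Diophantine equation is solvable if it is solvable modulo every
ideal; see \cite{BBL} for the number field case. Over function fields, Sun
\cite{Sun1,Sun2} proved this under restrictions on the equations or on the group.

\begin{theoremalph}
\label{thm:skolem}
Let $S$ be a finite nonempty set of places of $K$, let $\Gamma$ be a subgroup of
$(\cO_S^\times)^d$, and let
$f_1,\dots,f_s\in\cO_S[X_1^{\pm1},\dots,X_d^{\pm1}]$. If the system
$f_1=\dots=f_s=0$ has a solution in $\Gamma$ modulo every nonzero ideal of
$\cO_S$, then it has a solution in $\Gamma$.
\end{theoremalph}

Theorems~\ref{thm:aml} and~\ref{thm:skolem} are deduced from
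Theorem~\ref{thm:main}, in which the local conditions are imposed only at a
positive proportion of places.

\subsection{Fundamental groups}

Tamagawa \cite{Ta} and Mochizuki \cite{Mo} proved that isomorphisms between the
fundamental groups of hyperbolic curves over finite fields are geometric. For open
homomorphisms, Creutz and Voloch \cite{CV2} related the corresponding conjecture
to \eqref{eq:conj}; see \cite{ST} for birational results. Following these authors,
call a homomorphism \emph{well-behaved} if it maps the decomposition group of
each closed point into the decomposition group of a closed point.

\begin{theoremalph}
\label{thm:hom}
Let $D$ and $C$ be smooth, projective, geometrically connected curves over
$\F_q$, with $C$ of genus at least two. Every open, well-behaved homomorphism
$\pi_1(D)\to\pi_1(C)$ over $\Gal(\overline\F_q/\F_q)$ is induced, up to conjugation,
by a nonconstant $\F_q$-morphism $D\to C$.
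\end{theoremalph}

The proof shows that a Frobenius-equivariant homomorphism of Jacobians over
$\overline\F_q$ carrying $D$ into $C$ is algebraic, up to a profinite power of
Frobenius. For isomorphisms, this was conjectured by Bogomolov, Korotiaev, and
Tschinkel \cite{BKT} and proved by Zilber \cite{Zi}, using model theory.

\subsection{Organization}

Section~\ref{sect:setup} states the approximation theorem.
Section~\ref{sect:constant} proves it for constant subvarieties and
Frobenius-divisible points, and Section~\ref{sect:descent} reduces the general
case to that one. Section~\ref{sect:local-global} proves
Theorems~\ref{thm:curves}--\ref{thm:skolem}, and Section~\ref{sect:pi1} proves
Theorem~\ref{thm:hom}.

\section{Profinite points and their values}
\label{sect:setup}

\subsection{Heights and Frobenius}

Let $k=\overline\F_p$. Let $U$ be a smooth, geometrically connected curve over
$\F_q$, with compactification $D$, and put $K=\F_q(U)$ and $\cK=k(U)$. Let $G$ be
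an abelian variety or a split torus over $\F_q$, written additively in both cases,
with Frobenius endomorphism $F$. The group $M=G(U)$ of $\F_q$-morphisms $U\to G$
is finitely generated, with torsion subgroup $G(\F_q)$.

Embed $G$ in a projective space over $\F_q$. For an abelian variety use a
symmetric very ample bundle, and for a torus use the inclusion
$\mathbb G_m^d\subset\PP^d$. For $y\in G(K)$, let $h(y)$ be the degree of
$y^*\cO(1)$ on $D$. For a tuple, let $h$ be the sum of the heights of its entries.
Then $h(Fy)=q\,h(y)$. We use two further properties.
\begin{enumerate}[label=(H\arabic*)]
\item \label{H1}
For each closed $Z\subseteq G^r$ defined over $\F_q$ there is $c$ such that, if
$v\in G^r(K)$ is not in $Z(K)$, then $v(x)\in Z$ for at most $c\,h(v)$ points
$x\in U(k)$. In particular, distinct $y,y'\in G(K)$ agree at no more than
$c\,(h(y)+h(y'))$ points.
\item \label{H2}
For each $\F_q$-morphism $R$ from a locally closed subvariety
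$Z^\circ\subseteq G^r$ to $G$ there is $c$ such that $h(R(v))\le c\,h(v)$ for all
$v\in Z^\circ(K)$.
\end{enumerate}
Both hold because $Z$ is cut out, and $R$ is locally given, by finitely many
multihomogeneous forms with constant coefficients.

There is a norm on $M_\R=M\otimes\R$ such that, for some $\kappa\in\{1,2\}$,
\begin{equation}
\label{eq:norm}
h(a)\le\|a\|^\kappa \quad (a\in M),\qquad
\|F\xi\|=q^{1/\kappa}\|\xi\| \quad (\xi\in M_\R).
\end{equation}
For an abelian variety, $h$ is a positive definite quadratic form on $M_\R$, and we
take its square root, with $\kappa=2$. For a torus, we take the total number of
zeros and poles of the coordinates, with $\kappa=1$.

Let $\Gamma\le M$ be an $F$-stable subgroup. By \eqref{eq:norm}, $F^n$ and $F^n-1$
are invertible on $\Gamma_\R$, so their images in $\Gamma$ have finite index. The
\emph{saturation} $\Gamma'$ of $\Gamma$ is the preimage of $\Gamma_\R$ in $M$. It is
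$F$-stable and contains $\Gamma$ with finite index.

The profinite completion $\wG=\Gamma\otimes\widehat\Z$ is a closed subgroup of
$\wM$. The endomorphisms $F^{m!}$ of $\wM$ converge to an idempotent $\iota$, with
image $\bigcap_m F^m\wM$. We call the elements of this image \emph{$F$-divisible}.
Looking at the finite quotients of $\wM$, one sees that
\begin{equation}
\label{eq:to-zero}
F^n(F^n-1)\wM\longrightarrow 0
\quad\text{as $n$ becomes divisible by every integer.}
\end{equation}

For $x\in U(k)$, let $\cO_x$ be the completed local ring of $U_k$ at $x$, with
fraction field $\cK_x$. The map $M\to G(\cO_x)$ factors through the profinite
group $G(\cO_v)$, where $v$ is the place of $K$ below $x$. Hence each $\psi\in\wM$
has a \emph{germ} $\psi_x\in G(\cO_x)$ and a \emph{value} $\psi(x)\in G(k)$. If
$x\in U(\F_{q^n})$, then $\psi(x)$ lies in $G(\F_{q^n})$ and depends only on $\psi$
modulo $(F^n-1)\wM$. In particular, $\psi$ and $\iota\psi$ have the same values.

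\subsection{The approximation theorem}

Fix an ultrafilter $\omega$ on the positive integers containing the set of
multiples of each integer. For $\Sigma\subseteq U(k)$, put
\[
\mu(\Sigma)=\lim_{n\to\omega}\ p^{-n}\,\#\bigl(\Sigma\cap U(\F_{p^n})\bigr).
\]
This is a finitely additive measure, of total mass $1$ by the Weil bound. If
$\mu(\Sigma)>\delta$, then $\#(\Sigma\cap U(\F_{q^n}))\ge\delta q^n$ for arbitrarily
divisible $n$.

\begin{theorem}
\label{thm:main}
Let $\Gamma\le G(U)$ be an $F$-stable subgroup, let $Y\subseteq G_\cK$ be a closed
subset, and let $\psi\in\wG$. If
\[
\mu\{x\in U(k):\psi_x\in Y(\cK_x)\}>0,
\]
then $\psi$ lies in the closure of $\Gamma\cap Y(\cK)$ in $\wG$.
\end{theorem}

The statement is unchanged if $q$ is replaced by a power, and we do so freely.
We write $\Gamma\cap Y$ for $\Gamma\cap Y(\cK)$. Two further reductions will be used.

\begin{lemma}
\label{lem:reduce}
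Let $\psi\in\wG$. Then $\psi$ lies in the closure of $\Gamma\cap Y$ in each of the
following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \label{red-sat}
$\psi$ lies in the closure of $\Gamma'\cap Y$.
\item \label{red-quot}
$Y$ is the preimage of a closed subset $\bar Y$ under a quotient map
$G\to G/H$ over $\F_q$, and the image $\bar\psi$ of $\psi$ lies in the closure of
$\bar\Gamma\cap\bar Y$, where $\bar\Gamma$ is the image of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{red-sat}, note that $\wG$ is open in the completion of $\Gamma'$ and meets
$\Gamma'$ in $\Gamma$. For \ref{red-quot}, let $\Gamma_1\le\Gamma$ have finite index,
and let $\gamma\in\Gamma$ represent $\psi$ modulo $\widehat\Gamma_1$. The coset
$\bar\gamma+\bar\Gamma_1$ meets $\bar Y$, so $\gamma+\Gamma_1$ meets $Y$.
\end{proof}

\subsection{From values to congruences}

\begin{lemma}
\label{lem:weil}
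For each $\delta>0$ there is an integer $N\ge1$ with the following property. If
$n$ is large enough and $\psi\in\wM$ vanishes at $\delta q^n$ or more points of
$U(\F_{q^n})$, then $N\psi\in(F^n-1)\wM$.
\end{lemma}

\begin{proof}
Put $Q=q^n$, and represent $\psi$ modulo $(F^n-1)\wM$ by $a\in M$. Pulling back
the Lang isogeny $F^n-1$ along $a$ gives a $G(\F_Q)$-torsor over $U_{\F_Q}$, whose
Frobenius element at $x\in U(\F_Q)$ is $a(x)$. It is unramified on $D$ if $G$ is an
abelian variety, and tame if $G$ is a torus. Let $H\le G(\F_Q)$ be its geometric
monodromy group.

If a character $\chi$ of $G(\F_Q)$ is nontrivial on $H$, the Weil bound gives
$|\sum_x\chi(a(x))|\le b\sqrt Q$, where $b=2g(D)+\#(D\setminus U)(k)$. Averaging
over all characters, we get
\[
\delta Q\le \#U(\F_Q)/\#H+b\sqrt Q .
\]
So $\#H\le4/\delta$ for large $n$. Put $N=\lceil4/\delta\rceil!$. The torsor attached
to $Na$ is geometrically trivial, and it splits at a zero of $a$, so it is trivial.
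Thus $Na=(F^n-1)a'$ with $a'\in G(U_{\F_Q})$.

The cocycle $\sigma\mapsto\sigma a'-a'$ on $\Gal(\F_Q/\F_q)$ takes values in
$G(\F_Q)$, and it is a coboundary by Lang's theorem. Subtracting a point of
$G(\F_Q)$ from $a'$, which does not change $(F^n-1)a'$, we obtain $a'\in M$.
\end{proof}

\section{Constant subvarieties}
\label{sect:constant}

This section proves the following proposition, which involves only values and not
germs.

\begin{proposition}
\label{prop:constant}
Let $\Gamma\le M$ be $F$-stable, let $Y\subseteq G_k$ be closed, and let $\psi\in\wG$
be $F$-divisible. If $\mu\{x:\psi(x)\in Y\}>0$, then $\psi$ lies in the closure of
$\Gamma\cap Y$.
\end{proposition}

\subsection{Differences of Frobenius twists}

In the next two lemmas, $Y\subseteq G$ is a geometrically integral closed
subvariety over $\F_q$. Put $r=\dim Y+1$, and let $Z$ be the closure of the image of
\[
\beta\colon Y^{r+1}\longrightarrow G^r,\qquad
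(y_0,\dots,y_r)\longmapsto(y_1-y_0,\dots,y_r-y_0).
\]
This is the difference map of Faltings and Zhang; compare \cite{Zh}.

\begin{lemma}
\label{lem:difference}
Suppose that $Y+t\ne Y$ for all nonzero $t\in G(k)$. Then there are an integer
$e\ge0$, a dense open subset $Z^\circ\subseteq Z$, and a morphism
$R\colon Z^\circ\to Y$ over $\F_q$, such that $R\circ\beta=F^e\circ\pr_0$ on
$\beta^{-1}(Z^\circ)$.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_r$ be independent generic points of $Y$ over $k$. The fiber of
$\beta$ through them is identified with $T_r$, where
$T_j=\bigcap_{i\le j}(Y-y_i)$. Let $E_j$ be the algebraic closure of
$k(y_0,\dots,y_j)$.

Every component of $T_j$ other than $\{0\}$ contains a nonzero point
$t\in G(E_j)$. The stabilizer of $Y$ has no nonzero geometric point, and
$y_{j+1}$ is generic over $E_j$, so $y_{j+1}+t\notin Y$. Thus that component is not
contained in $T_{j+1}$. The dimension of $T_j\setminus\{0\}$ therefore drops at each
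step, and $T_r=\{0\}$.

It follows that $\F_q(Y^{r+1})$ is a finite, purely inseparable extension of
$\F_q(Z)$. For large $e$, its $q^e$-th powers lie in $\F_q(Z)$, and this gives $R$.
\end{proof}

\begin{lemma}
\label{lem:twists}
For each proper closed subset $W\subset Y^{r+1}$ over $\F_q$ there is $\ell\ge1$
with the following property. If $0\le i_0<\dots<i_r$ and all consecutive
differences are at least $\ell$, then the map
$y\mapsto(F^{i_0}y,\dots,F^{i_r}y)$ does not carry $Y$ into $W$.
\end{lemma}

\begin{proof}
Let $B$ be the coordinate ring of a nonempty affine open subset of $Y$ over
$\F_q$. It is enough to show, for every $s\ge0$ and every nonzero
$P\in B^{\otimes(s+1)}$, that $P(F^{i_0}y,\dots,F^{i_s}y)\ne0$ when the gaps are
large. This is clear for $s=0$.

For $s>0$, write $P=\sum_ja_j\otimes P_j$, with the $a_j$ linearly independent over
$\F_q$ and the $P_j$ nonzero. By induction, the functions
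$b_j=P_j(y,F^{i_2-i_1}y,\dots,F^{i_s-i_1}y)$ are nonzero. The function in question is
the $q^{i_0}$-th power of $\sum_ja_jb_j^{\,q^{i_1-i_0}}$. Since
$\bigcap_m\F_q(Y)^{q^m}=\F_q$, the $a_j$ are linearly independent over
$\F_q(Y)^{q^m}$ for all large $m$. So the sum is nonzero.
\end{proof}

\subsection{The box argument}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:constant}}]
\emph{Step 1: reductions.} We may take $Y$ minimal among the closed sets
satisfying the hypothesis. Then $Y$ is irreducible, and
\begin{equation}
\label{eq:minimal}
\mu\{x:\psi(x)\in Y_1\}=0\quad\text{for every proper closed subset } Y_1\subset Y .
\end{equation}
Enlarge $q$ so that $Y$ is defined over $\F_q$. Dividing $G$ by the reduced
stabilizer of $Y$ preserves \eqref{eq:minimal}. By
Lemma~\ref{lem:reduce}\ref{red-quot}, we may thus assume that
Lemma~\ref{lem:difference} applies. Fix $e$, $Z^\circ$, $R$ as in that lemma, and fix
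$\ell$ as in Lemma~\ref{lem:twists} for $W=Y^{r+1}\setminus\beta^{-1}(Z^\circ)$. Put
$2\delta=\mu\{x:\psi(x)\in Y\}$.

Below, the constants implied by $O(\,\cdot\,)$ depend only on the data fixed so
far. We choose $\varepsilon>0$ so small that each of the finitely many bounds
$O(\varepsilon^\kappa Q)$ obtained from \ref{H1} is less than $\delta Q$.

\smallskip
\emph{Step 2: small differences.} Cover the torus $\Gamma_\R/\Gamma$ by $T$ sets of
diameter at most $\varepsilon$, and put $I=(T+1)(Tr\ell+1)$. Let $Y_1$ be the set of
$y\in Y$ such that $(F^{i_0}y,\dots,F^{i_r}y)\in W$ for some
$0\le i_0<\dots<i_r<I$ with gaps at least $\ell$. By Lemma~\ref{lem:twists}, it is a
proper closed subset of $Y$. By \eqref{eq:minimal}, there are arbitrarily divisible
$n$ for which, with $Q=q^n$, the set
\[
\Sigma_n=\{x\in U(\F_Q):\psi(x)\in Y\setminus Y_1\}
\]
has at least $\delta Q$ elements. Fix such an $n$.

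Choose $a\in\Gamma$ congruent to $\psi$ modulo $(F^n-1)\wG$, and put
$\xi=(F^n-1)^{-1}a\in\Gamma_\R$. Color each index $0\le i<I$ by one of the $T$ sets
containing the class of $F^i\xi$. If $i$ and $j$ have the same color, there is
$m\in\Gamma$ with $\|(F^j-F^i)\xi-m\|\le\varepsilon$. Put
\[
v_{ij}=(F^j-F^i)\,a-(F^n-1)\,m\in\Gamma .
\]
Its image in $\Gamma_\R$ is $(F^n-1)\bigl((F^j-F^i)\xi-m\bigr)$. Hence, by
\eqref{eq:norm},
\begin{equation}
\label{eq:small}
h(v_{ij})\le(2\varepsilon)^\kappa Q,\qquad
v_{ij}(x)=F^j\psi(x)-F^i\psi(x)\quad\text{for } x\in U(\F_Q).
\end{equation}

\smallskip
\emph{Step 3: maps to $Y$.} Call an index $i$ \emph{good} if at least $r\ell$ larger
indices have its color. Then there are $i=i_0<\dots<i_r$ of one color, with gaps at
least $\ell$. Put $v=(v_{i_0i_1},\dots,v_{i_0i_r})\in G^r(K)$. Since $F(Y)=Y$,
formula \eqref{eq:small} gives
\[
v(x)=\beta\bigl(F^{i_0}\psi(x),\dots,F^{i_r}\psi(x)\bigr)\in Z^\circ
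\quad\text{for } x\in\Sigma_n .
\]
If $v$ were not in $Z(K)$, then \ref{H1} would give
$\#\Sigma_n=O(\varepsilon^\kappa Q)$, contrary to the choice of $\varepsilon$. So
$v\in Z(K)$, and in fact $v\in Z^\circ(K)$, as some of its values lie in $Z^\circ$.
By \ref{H2} and Lemma~\ref{lem:difference}, the point $y_i=R(v)\in Y(K)$ satisfies
\begin{equation}
\label{eq:yi}
h(y_i)=O(\varepsilon^\kappa Q),\qquad
y_i(x)=F^{e+i}\psi(x)\quad\text{for } x\in\Sigma_n .
\end{equation}

\smallskip
\emph{Step 4: one of these maps lies in $\Gamma'$.} At most $Tr\ell$ indices are not
good. By the choice of $I$, there are $T+1$ consecutive good indices. Two of them,
say $i<j$, have the same color.

For $i\le l<j$, the points $y_{l+1}$ and $Fy_l$ have height
$O(\varepsilon^\kappa Q)$ and agree on $\Sigma_n$. So they are equal, by \ref{H1}.
The same applies to $y_j$ and $y_i+F^ev_{ij}$, by \eqref{eq:small}, \eqref{eq:yi}, and
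\ref{H2} for the addition map. Therefore
\[
(F^{j-i}-1)\,y_i=F^ev_{ij}\in\Gamma .
\]
If $G$ is a torus, this shows that the coordinates of $y_i$ have no zeros or poles on
$U$. So $y_i\in M$ in both cases. As $F^{j-i}-1$ is invertible on both $M_\R$ and
$\Gamma_\R$, we conclude that $y_i\in\Gamma'$.

\smallskip
\emph{Step 5: passage to the limit.} Choose $s\ge n$ with $s+e+i\equiv0\pmod n$,
and put $z_n=F^sy_i$. Then $z_n\in\Gamma'\cap Y$, and $z_n(x)=\psi(x)$ for
$x\in\Sigma_n$. By Lemma~\ref{lem:weil}, for large $n$ we have
$N(z_n-\psi)\in(F^n-1)\wM$, with $N$ independent of $n$. Also
$z_n-\psi\in F^n\wM$, because $\psi$ is $F$-divisible. Since $F^n$ and $F^n-1$
commute and differ by the identity,
\[
N(z_n-\psi)\in F^n(F^n-1)\wM .
\]

Let $n$ run through a sequence that becomes divisible by every integer, and let
$z\in\wM$ be a cluster point of the $z_n$. By \eqref{eq:to-zero}, the element
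$t=z-\psi$ is torsion, so $t\in G(\F_q)$. All values of $z$ lie in $Y$. Hence
$\psi(x)\in Y\cap(Y-t)$ whenever $\psi(x)\in Y$, and \eqref{eq:minimal} forces
$Y+t=Y$. So $t=0$, and $\psi=z$ lies in the closure of $\Gamma'\cap Y$.
Lemma~\ref{lem:reduce}\ref{red-sat} completes the proof.
\end{proof}

\section{Arbitrary subvarieties}
\label{sect:descent}

\subsection{Frobenius descent}

We now use the germs of $\psi$. The argument adapts the Frobenius descent of
Abramovich and Voloch \cite{AV}, which is also used for constant curves in
\cite{CV1}.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Take $Y$ minimal among the closed subsets of $G_\cK$ satisfying the hypothesis,
and give it the reduced structure. For each $m\ge1$, write
\[
\psi=\gamma_m+F^m\psi_m,\qquad \gamma_m\in\Gamma,\quad\psi_m\in\wG,
\]
and put $E_m=\cK^{q^m}$. Note that $\bigcap_mE_m=k$.

\smallskip
\emph{Step 1: $Y-\gamma_m$ is defined over $E_m$.} Fix a basis $(\lambda_j)$ of $\cK$
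over $E_m$. On an affine open subset of $G_k$, write each element of the ideal of
$Y-\gamma_m$ as $\sum_j\lambda_jf_j$, with the $f_j$ defined over $E_m$. The $f_j$
cut out a closed subscheme $Y_m$ of $G_{E_m}$, and $(Y_m)_\cK$ is a closed
subscheme of $Y-\gamma_m$.

For $x\in U(k)$, the $\lambda_j$ are also a basis of $\cK_x$ over $\cK_x^{q^m}$, since
this is true of the first $q^m$ powers of a uniformizer at $x$. The point
$\psi_x-\gamma_m=F^m(\psi_m)_x$ has coordinates in $\cK_x^{q^m}$. So if it lies on
$Y-\gamma_m$, then it lies on $Y_m$. By minimality, $(Y_m)_\cK$ and $Y-\gamma_m$ have
the same support. As the latter is reduced, they are equal.

\smallskip
\emph{Step 2: $Y$ is a translate of a constant variety, modulo its stabilizer.} Let
$\bar G$ be $G$ or $\PP^d$, according as $G$ is an abelian variety or a torus. The
group $G$ acts on the Hilbert scheme of $\bar G_k$, and the closure of $Y$ defines a
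$\cK$-point $[Y]$ of that scheme. The orbit $O$ of $[Y]$ is also the orbit of the
$E_m$-point $[Y-\gamma_m]$. So the closure of $O$ is defined over every $E_m$, hence
over $k$. Its open orbit $O$ is then defined over $k$ as well.

Choose a $k$-point $[Y_0]$ of $O$, with stabilizer scheme $H$, and identify $O$ with
$G/H$. Then $[Y]$ becomes a point $c\in(G/H)(\cK)$, and $Y$ is the preimage of
$Y_0/H+c$. Moreover, $c$ minus the image of $\gamma_m$ corresponds to
$[Y-\gamma_m]$, so it is defined over $E_m$.

Enlarge $q$ so that $H$, $Y_0$, and $c$ are defined over $\F_q$, $\F_q$, and $K$
respectively, and keep the corresponding subsequence of the $\gamma_m$. By
Lemma~\ref{lem:reduce}\ref{red-quot}, we may replace $G$ by $G/H$. Thus
\[
Y=Y_0+c,\qquad c-\gamma_m\in G(E_m)=F^mG(\cK)\quad\text{for all } m .
\]

\smallskip
\emph{Step 3: conclusion.} If $G$ is a torus, the divisor on $U$ of each coordinate
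of $c$ is divisible by every power of $q$, so it vanishes. Hence $c\in M$ in both
cases. Since $F$ is injective on $G(\cK)$ and commutes with $\Gal(k/\F_q)$, we get
$c-\gamma_m\in F^mM$.

Two things follow. First, $\psi-c$ is $F$-divisible. Second, the image of $c$ in the
lattice $M/\Gamma'$ is divisible by every power of $F$. It is therefore zero, because
$F$ multiplies the quotient norm by $q^{1/\kappa}>1$. So $c\in\Gamma'$.

Whenever $\psi_x\in Y$, the germ $(\psi-c)_x$ lies in $Y_0$, and so does its value.
Proposition~\ref{prop:constant}, applied to $\Gamma'$, $Y_0$, and $\psi-c$, shows that
$\psi$ lies in the closure of $\Gamma'\cap Y$. Now apply
Lemma~\ref{lem:reduce}\ref{red-sat}.
\end{proof}

\subsection{Scope of the argument}

The proof of Theorem~\ref{thm:main} uses no form of the Mordell--Lang theorem.
Its arithmetic inputs are the finite generation of $M$, Lang's theorem, and the Weil
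bound for curves.

\begin{remark}
Germs cannot be replaced by values in Theorem~\ref{thm:main}, nor all ideals by
prime ideals in Theorem~\ref{thm:skolem}. For $p$ odd, consider the equation
\[
t^{2+pa}+(1-t)^{2+pa}=1
\]
over $\F_p[t,t^{-1},(1-t)^{-1}]$, in the unknown $a\in\Z$. Modulo a prime of degree
$n$, it is solved by any $a$ with $2+pa\equiv1\pmod{p^n-1}$. It has no exact solution,
since differentiating would give $2+pa=1$.
\end{remark}

\section{Local--global principles}
\label{sect:local-global}

\subsection{Exponential equations}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:skolem}}]
Take $U=\operatorname{Spec}\cO_S$ and $G=\mathbb G_m^d$, and let $Y$ be the zero
locus of the $f_i$. Every subgroup of $G(U)$ is $F$-stable, since $F$ is the $q$-th
power map. For each nonzero ideal of $\cO_S$, the elements of $\wG$ that solve the
system modulo that ideal form a nonempty closed set. By compactness, some $\psi$
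lies in all of these sets, and then $\psi_x\in Y$ for all $x\in U(k)$. By
Theorem~\ref{thm:main}, the set $\Gamma\cap Y$ is nonempty.
\end{proof}

\subsection{The Brauer--Manin set}

We need one external result. If $A_0$ is a constant abelian variety over a global
function field $L$, then
\begin{equation}
\label{eq:milne}
A_0(\Ad_L)^{\Br}=\overline{A_0(L)} .
\end{equation}
This combines Milne's theorem that the Tate--Shafarevich group of a constant
abelian variety is finite \cite{Mi} with the Cassels--Tate dual exact sequence
\cite{GT}; see \cite[\S4]{PV}.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:aml}}]
Choose a finite Galois extension $L/K$, with constant field $\F_q$, such that
$A_L\cong(A_0)_L$ for an abelian variety $A_0$ over $\F_q$. Put $M=A_0(L)$. We apply
Theorem~\ref{thm:main} to $G=A_0$ and to the complete curve with function field $L$.

\ref{aml-i} An element $\sigma\in\Gal(L/K)$ acts on $M=A(L)$ by conjugating
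coordinates and then applying an isomorphism $A_0^\sigma\to A_0$ over $L$. Such an
isomorphism is defined over $\F_q$, so the action commutes with $F$. Hence
$\Gamma=A(K)$ is $F$-stable.

By compactness, every point of $\overline{A(K)}$ is the image of some $\psi\in\wG$.
If that point lies in $Y(\Ad_K)$, then all germs of $\psi$ lie in $Y$. By
Theorem~\ref{thm:main}, $\psi$ is a limit of elements of $\Gamma\cap Y=Y(K)$. This
proves one inclusion, and the other is clear.

\ref{aml-ii} Let $Y$ lie in the torsor $X$, and let $P\in Y(\Ad_K)^{\Br}$. By
functoriality, $P\in X(\Ad_K)^{\Br}$. Enlarge $L$ so that $X$ has an $L$-point, and
use it to identify $X_L$ with $(A_0)_L$. The pairing of $P$, viewed over $L$, with a
class in $\Br(X_L)$ equals the pairing of $P$ with its corestriction. So
\eqref{eq:milne} shows that $P$ is the image of some $\psi\in\wM$.

By Theorem~\ref{thm:main} for the subvariety $\{0\}$, the map
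$\wM\to A_0(\Ad_L)$ is injective. Thus $\psi$ is fixed by the affine action of
$\Delta=\Gal(L/K)$ that extends its action on $X(L)=M$. Since $M$ is finitely
generated and $\widehat\Z$ is flat, we have
$H^i(\Delta,\wM)=H^i(\Delta,M)\otimes\widehat\Z$ for all $i$. For $i=1$, this shows
that the affine action already has a fixed point in $M$. So $X(K)\neq\emptyset$, and we
may take $X=A$. For $i=0$, it then shows that $P\in\overline{A(K)}$. By part
\ref{aml-i}, $P\in\overline{Y(K)}$.

The reverse inclusion holds because $Y(\Ad_K)^{\Br}$ is closed and contains $Y(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:curves}}]
If $C$ is not isotrivial, the main theorem of \cite{CV3} states that
$C(\Ad_K)^{\Br}=C(K)$. If $C$ is isotrivial, so is its Jacobian, and
Theorem~\ref{thm:aml}\ref{aml-ii} applies to the embedding of $C$ in the torsor
$\Pic^1_C$.
\end{proof}

Theorem~\ref{thm:aml} and \cite{Cr} treat the two extreme kinds of abelian variety.
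We have not treated those with factors of both kinds.

\begin{question}
Does \eqref{eq:aml} hold for subvarieties of the product of a constant abelian
variety with one that has no isotrivial quotient?
\end{question}

\section{Homomorphisms of fundamental groups}
\label{sect:pi1}

\subsection{Maps on points}

Let $\phi\colon\pi_1(D)\to\pi_1(C)$ be as in Theorem~\ref{thm:hom}, and let
$\widetilde D$ and $\widetilde C$ be the universal covers. We use unramified class
field theory: for a complete curve $X$ over a finite field, $\pi_1(X)^{\mathrm{ab}}$ is
the profinite completion of $\Pic(X)$, and the Frobenius element of a point
corresponds to its class.

It follows that the decomposition groups of two distinct closed points of
$\widetilde C$ have no open subgroup in common. Otherwise, a suitable finite cover
of $C$ would have two distinct rational points with the same Frobenius element,
which is impossible in positive genus.

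Since $\phi$ is well-behaved, each closed point $z$ of $\widetilde D$ therefore
determines a unique closed point $\theta(z)$ of $\widetilde C$ whose decomposition
group contains the image of that of $z$. By uniqueness,
\begin{equation}
\label{eq:equivariant}
\theta(\gamma z)=\phi(\gamma)\,\theta(z)\qquad(\gamma\in\pi_1(D)).
\end{equation}
So $\theta$ induces a Frobenius-equivariant map $\theta_0\colon D(k)\to C(k)$. Note
that $F^s$ acts on $C(k)$ for every $s\in\widehat\Z$.

\begin{proposition}
\label{prop:points}
There are a nonconstant $\F_q$-morphism $f\colon D\to C$ and $s\in\widehat\Z$ such that
$\theta_0=F^s\circ f$.
\end{proposition}

\begin{proof}
The abelianized geometric fundamental groups are the \'etale Tate modules of $J_D$
and $J_C$, and $\phi$ induces a Frobenius-equivariant map between them. By Tate's
theorem \cite{Tate}, this map is induced by some
$u\in\Hom(J_D,J_C)\otimes\widehat\Z$. At the prime $p$ we use the version for
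$p$-divisible groups \cite{WM}, together with the fact that the \'etale part is a direct
summand over a perfect field. Class field theory over the extensions of $\F_q$ gives
\[
u[x-x']=[\theta_0(x)-\theta_0(x')]\qquad(x,x'\in D(k)).
\]

Choose an $\F_q$-rational divisor $z$ of degree one on $D$. Map $D$ to $J_D$ by
$x\mapsto[x-z]$, and embed $C$ in $J_C$ by $y\mapsto[y-\theta_0(z)]$. Composing the
first map with $u$ gives $\psi\in\wM$, where $M=J_C(\F_q(D))$, and
$\psi(x)=\theta_0(x)\in C$ for all $x$. By Proposition~\ref{prop:constant},
$\iota\psi$ is a limit of $\F_q$-morphisms $D\to C$.

By the theorem of de Franchis and Severi, these morphisms are the finitely many
constant ones and the maps $F^m\circ f$, with $m\ge0$ and $f$ in a finite set. As
$\iota\psi$ and $\psi$ have the same values, $\theta_0$ is either constant or of the
form $F^s\circ f$. If it were constant, $u$ would vanish on $J_D(k)$, hence on the Tate
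module. This is impossible, because $\phi$ is open.
\end{proof}

\subsection{Passing to covers}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:hom}}]
Conjugating $\phi$ by an element of $\pi_1(C)$ composes $\theta_0$ with an arbitrary
power $F^s$. By Proposition~\ref{prop:points}, we may assume that $\theta_0=f$ is a
morphism.

Let $\Pi\le\pi_1(C)$ be an open subgroup. The subgroups $\Pi$ and $\phi^{-1}(\Pi)$
define covers $C'\to C$ and $D'\to D$. After a constant extension, both curves are
geometrically connected over one field $\F_{q_1}$, with Frobenius $F_1$. The
restriction of $\phi$ again satisfies the hypotheses. So the map
$\theta'\colon D'(k)\to C'(k)$ induced by $\theta$ equals $F_1^s\circ f'$, for some
morphism $f'$ and some $s\in\widehat\Z$.

We claim that $s\in\Z$. Let $g_1\colon D'\to C$ be the composite of $f'$ with the
projection $C'\to C$, and let $g_2\colon D'\to C$ be the composite of the projection
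$D'\to D$ with $f$. Then $F_1^s\circ g_1=g_2$ on points. For large $n$, choose
$j\equiv s\pmod n$ with $|j|\le n/2$. If $j\ge0$, the morphisms $F_1^jg_1$ and $g_2$
have height $O(q_1^{n/2})$ and agree on $D'(\F_{q_1^n})$, so they are equal by
\ref{H1}. If $j<0$, the same holds for $g_1$ and $F_1^{-j}g_2$. In both cases
$q_1^{\,j}=\deg g_2/\deg g_1$. Thus $j$ does not depend on $n$, and $s=j$.

So $\theta'$ is a morphism between the perfections of $D'$ and $C'$ that lifts $g_2$.
Since $C'\to C$ is \'etale, it comes from a morphism $D'\to C'$. Passing to the limit
over $\Pi$, we see that $\theta$ is induced by a lift $\widetilde D\to\widetilde C$ of
$f$. By \eqref{eq:equivariant}, the homomorphism of fundamental groups defined by
this lift is $\phi$.
\end{proof}

The hypothesis on decomposition groups is what supplies the map $\theta$, and we do
not know how to remove it.

\begin{question}
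Is every open homomorphism $\pi_1(D)\to\pi_1(C)$ over $\Gal(k/\F_q)$ well-behaved?
\end{question}

\end{document}
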